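\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{natbib}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{exmp}{Example}

\newcommand{\mbR}{{\mathbb{R}}}
\newcommand{\NF}{\mathrm{NF}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}

\title{A dimension-free criterion for non-negative cross-curvature
and its application to perturbed projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Non-negative cross-curvature is a strong form of the Ma--Trudinger--Wang
condition of optimal transport. For the squared distance on a Riemannian
manifold it is a non-local condition, and it is difficult to verify.
In this paper, a local sufficient condition is given:
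the sectional curvature lies between $1$ and $\Lambda$, and its second
derivative along geodesics is at least $-\delta$, where $\delta>0$ depends
on $\Lambda$ but not on the dimension.
No upper bound on the second derivative is required.
The proof regards the Hessian of the cost as a minimum of index forms.
As an application, non-negative cross-curvature is shown to be stable under
$C^4$ perturbation of every compact rank one symmetric space, with one
threshold for all of them. This extends results of Delano\"e and Ge and of
Ge and Ye for nearly round spheres.
On all these manifolds the injectivity domains and the set of cost-convex
functions are convex.
\end{abstract}

\section{Introduction}

Optimal transport has brought new curvature conditions into Riemannian
geometry. For the cost $c=d^2/2$ on a compact manifold, optimal maps were
constructed by \cite{mccann2001}. Their regularity is governed by a
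fourth-order expression in $c$, which was found by \cite{ma2005} and named
the \textit{cross-curvature} by \cite{kim2010}.
The Ma--Trudinger--Wang (MTW) condition asks that it be non-negative on
orthogonal pairs of vectors. We study the stronger condition that it be
non-negative on all pairs. Unlike the MTW condition, this one passes to
products (\cite{kim2012}). It is also the condition behind convexity of the
set of cost-convex functions (\cite{sei2009}, \cite{FKM2011}).
We show that it follows from a positive pinching of the sectional curvature
and a lower bound on the second covariant derivative of the curvature
tensor (Theorem~\ref{thm:main}). The constants do not depend on the
dimension.

Let us recall what is known. The MTW condition implies non-negative
sectional curvature (\cite{loeper2009}), but positive sectional curvature
does not imply the MTW condition (\cite{kim2008}). Further necessary
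conditions involve derivatives of the curvature
(\cite{FRV2010}, \cite{lee2010}).
Non-negative cross-curvature was established for the round sphere by
\cite{kim2012} and \cite{FR2009}. The former paper also covers the complex
and quaternionic projective spaces, by means of Riemannian submersions.
\cite{DR2013} treated all positively curved locally symmetric spaces, and
\cite{LPZ2019} treated biquotients of compact Lie groups.
These proofs depend on exact symmetries of the metric.

It is natural to ask whether the property survives a perturbation of the
metric. There are two difficulties. The cross-curvature vanishes in some
directions on every manifold, and it becomes singular at conjugate points.
For the sphere both have been overcome.
Stability of the MTW condition was proved by \cite{FR2009} on $S^2$ and by
\cite{FRV2012} on $S^n$.
\cite{DG2011} showed that a surface whose Gauss curvature is $C^2$ close to
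$1$ has \textit{almost positive} cross-curvature, that is, the
cross-curvature is positive except in the unavoidable directions.
\cite{GY2021} treated manifolds of any dimension whose curvature tensor is
$C^2$ close to that of the round sphere.
These works compare the manifold with a space of constant curvature.
To our knowledge, stability of non-negative cross-curvature has remained
open for the complex, quaternionic and Cayley projective spaces, and even
for spheres no threshold independent of the dimension was known.

Our criterion settles both points. It uses no model space, and it needs no
separate analysis near conjugate points. Because its second-order hypothesis
is one-sided, it also applies to metrics whose curvature is far from
constant in the $C^2$ norm, and in this respect it is new already for
surfaces. From the criterion we deduce that the injectivity domains are
convex and that convex combinations of cost-convex functions are
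cost-convex.

The notation and the criterion are given in Section~\ref{sec:main}.
Section~\ref{sec:appl} contains the global consequences and examples.
The proofs are collected in Section~\ref{sec:proof}, and
Section~\ref{sec:discussion} comments on the limits of the result.

\section{Main theorem} \label{sec:main}

Let $M$ be a smooth, complete, connected Riemannian manifold of dimension
$n\geq 2$, and let $c(x,y)=d(x,y)^2/2$. We write
$R(a,b)=\nabla_a\nabla_b-\nabla_b\nabla_a-\nabla_{[a,b]}$ and
$R(a,b,a',b')=\langle R(a,b)b',a'\rangle$, so that $R(a,b,a,b)$ is the
sectional curvature if $a,b$ are orthonormal.
Put $|a\wedge b|^2=|a|^2|b|^2-\langle a,b\rangle^2$.
The norm $\|T\|$ of a tensor is always the operator norm, that is, the
supremum of $|T(a_1,\ldots,a_k)|$ over unit vectors.

For $x\in M$, the \textit{nonfocal domain} $\NF(x)$ is the set of
$v\in T_xM$ such that the geodesic $\exp_x(tv)$ has no point conjugate to
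$x$ for $0<t\leq 1$. It is open and star-shaped. The set of minimizing
velocities is
\[
 \cI(x)\ =\ \{v\in T_xM\mid d(x,\exp_xv)=|v|\}.
\]
It lies in the closure of $\NF(x)$, and its interior is the
\textit{injectivity domain}.

If $v\in\NF(x)$, the map $(x',v')\mapsto(x',\exp_{x'}v')$ is a
diffeomorphism near $(x,v)$. Hence
\begin{align}
 \hat c(x',\exp_{x'}v')\ =\ |v'|^2/2
 \label{eqn:branch}
\end{align}
defines a smooth function near $(x,\exp_xv)$. It agrees with $c$ when $v$ is
in the injectivity domain. Let $H_x(v)$ be the Hessian of
$\hat c(\cdot,\exp_xv)$ at $x$. The cross-curvature is
\[
 \cS_x(v)(\xi,\eta)\ =\
 -\left.\frac{d^2}{ds^2}\right|_{s=0}H_x(v+s\eta)(\xi,\xi),
 \qquad \xi,\eta\in T_xM.
\]
This is the normalization of \cite{DG2011}; for the extension from the
injectivity domain to $\NF(x)$, see also \cite{FR2009}.
It vanishes whenever $v$, $\xi$ and $\eta$ lie on one line.

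Let $P_v:T_xM\to T_{\exp_xv}M$ be the parallel transport along
$\exp_x(tv)$, and let $R_v=P_v^*R$. Thus $R_v$ is an algebraic curvature
tensor on the fixed space $T_xM$, and $R_0$ is the curvature tensor at $x$.
For smooth maps $w,z:[0,1]\to T_xM$, the \textit{index form} is
\[
 I_v(w,z)\ =\ \int_0^1\bigl\{\langle w',z'\rangle-R_{tv}(w,v,z,v)\bigr\}\,dt.
\]
We recall two classical facts (see \cite{CE1975}, Chapter~1).
First, $v\in\NF(x)$ if and only if $I_v$ is positive definite on the maps
vanishing at $t=0$ and $t=1$. Second, for such $v$, the second variation
formula and the index lemma give
\begin{align}
 H_x(v)(\xi,\xi)\ =\ \min\{I_v(w,w)\mid w(0)=\xi,\ w(1)=0\}.
 \label{eqn:minimum}
\end{align}
The unique minimizer solves the Jacobi equation $w''=-R_{tv}(w,v)v$.

Differentiating (\ref{eqn:minimum}) gives the formula on which the paper
rests.

\begin{lem}[Cross-curvature and the index form] \label{lem:formula}
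 Let $v\in\NF(x)$ and $\xi,\eta\in T_xM$. Let $w_s$ be the minimizer in
 (\ref{eqn:minimum}) for the velocity $v+s\eta$, and put $w=w_0$ and
 $I=I_v$. Denote by dots the derivatives of $w_s$ and $I_{v+s\eta}$ at
 $s=0$. Then
 \begin{align}
  \cS_x(v)(\xi,\eta)\ =\ -\ddot I(w,w)+2I(\dot w,\dot w).
  \label{eqn:formula}
 \end{align}
 Moreover, $I(\dot w,\dot w)\geq 0$, and every $z$ with $z(0)=z(1)=0$
 satisfies
 \begin{align}
  \dot I(w,z)^2\ \leq\ I(\dot w,\dot w)\,I(z,z).
  \label{eqn:schwarz}
 \end{align}
\end{lem}

\begin{rem} \label{rem:symmetric}
 If $\nabla R=0$, then $R_v=R_0$ for all $v$, and the first term of
 (\ref{eqn:formula}) is $2\int_0^1R_0(w,\eta,w,\eta)\,dt$. So the lemma shows
 at once that a locally symmetric space of non-negative sectional curvature
 has non-negative cross-curvature. Compare \cite{DR2013} and
 \cite{LPZ2019}.
 \qed
\end{rem}

For $\Lambda\geq 1$ and $\delta>0$, we say that $M$ satisfies
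\textit{condition} $(\Lambda,\delta)$ if
\begin{align}
 1\ \leq\ R(a,b,a,b)\ \leq\ \Lambda
 \quad\mbox{and}\quad
 (\nabla^2_{u,u}R)(a,b,a,b)\ \geq\ -\delta
 \label{eqn:condition}
\end{align}
at every point, for all unit vectors $u$ and all orthonormal pairs $a,b$.
The second inequality says that the sectional curvature of a plane, carried
by parallel transport along a unit speed geodesic, has second derivative at
least $-\delta$. By the Bonnet--Myers theorem, such a manifold is compact
and $|v|<\pi$ on $\NF(x)$.

\begin{thm}[Curvature criterion] \label{thm:main}
 For each $\Lambda\geq 1$ there are $\delta(\Lambda)>0$ and
 $\kappa(\Lambda)>0$, independent of the dimension, with the following
 property. If $M$ satisfies condition $(\Lambda,\delta(\Lambda))$, then
 \[
  \cS_x(v)(\xi,\eta)\ \geq\ \kappa(\Lambda)
  \left(|\xi\wedge\eta|^2+|v\wedge\xi|^2|\eta|^2
  +|v\wedge\eta|^2|\xi|^2\right)
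 \]
 for all $x\in M$, $v\in\NF(x)$ and $\xi,\eta\in T_xM$.
 In particular, $M$ has almost positive cross-curvature and satisfies the
 MTW condition.
\end{thm}

\begin{rem}
 The lower bound has the form introduced in Theorem~2 of \cite{DG2011}.
 Their hypothesis is that $n=2$, that the Gauss curvature $K$ has minimum
 $1$, and that $\|K-1\|_{C^2}$ is small. This is a special case of
 (\ref{eqn:condition}). Some lower bound on $\nabla^2R$ is necessary
 (Remark~\ref{rem:necessary}), whereas an upper bound is not
 (Example~\ref{exmp:one-sided}).
 \qed
\end{rem}

\section{Application to convexity and stability} \label{sec:appl}

\subsection{Injectivity domains and cost-convex functions}

Theorem~\ref{thm:main} holds up to the first conjugate point. For this
reason it can be integrated without any prior knowledge of the cut locus.

\begin{thm}[Global convexity] \label{thm:global}
 Let $M$ satisfy condition $(\Lambda,\delta(\Lambda))$ and let $x\in M$.
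 \begin{enumerate}
  \item[(i)] The domain $\NF(x)$ is convex.
  \item[(ii)] For every $z\in M$, the function
   $f_z(v)=c(z,\exp_xv)-|v|^2/2$ is concave on the closure of $\NF(x)$.
  \item[(iii)] The set $\cI(x)$, and hence the injectivity domain, is convex.
 \end{enumerate}
\end{thm}

A function $\phi:M\to\mbR$ on a compact manifold is cost-convex, or
\textit{$c$-convex}, if every $x\in M$ minimizes $\phi+c(\cdot,y)$ for some
$y\in M$.

\begin{cor} \label{cor:convex}
 If $M$ satisfies condition $(\Lambda,\delta(\Lambda))$, the $c$-convex
 functions on $M$ form a convex set.
\end{cor}

\begin{rem}
 For the round sphere, Corollary~\ref{cor:convex} is Lemma~1 of
 \cite{sei2009}; see \cite{FKM2011} for smooth costs.
 For nearly round spheres, (i) and (iii) are in \cite{FRV2012}, with uniform
 convexity. The recent preprint \cite{openai2026a} derives convexity of the
 injectivity domains from the MTW condition on any compact manifold.
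 Combined with Theorem~\ref{thm:main}, it gives another route to (iii).
 Likewise, Theorem~\ref{thm:main} supplies the hypothesis of
 \cite{openai2026b}, according to which optimal maps between densities bounded
 away from zero and infinity are bi-H\"older homeomorphisms.
 Our proofs use neither preprint.
 Finally, by the main theorem of \cite{LPZ2019}, properties (ii) and (iii)
 imply that $M$ satisfies all bipolar comparisons.
 \qed
\end{rem}

\subsection{Examples}

In the first three examples the sectional curvature lies in
$[1-O(\varepsilon),4+O(\varepsilon)]$, and the second inequality of
(\ref{eqn:condition}) holds with $\delta=O(\varepsilon)$, where the implied
constants are absolute. Hence there is an absolute constant
$\varepsilon_0>0$ such that, for $\varepsilon\leq\varepsilon_0$, a constant
multiple of the metric satisfies condition $(5,\delta(5))$. Almost positivity
and the convexity properties above are invariant under scaling.

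\begin{exmp}[Perturbed projective spaces] \label{exmp:projective}
 Let $(M,g_0)$ be one of $S^n$, $\mbR P^n$, $\mathbb{C}P^m$, $\mathbb{H}P^m$
 and $\mathbb{O}P^2$, with its symmetric metric scaled so that the minimum of
 the sectional curvature is $1$. Its curvature tensor is parallel for the
 Levi-Civita connection $\nabla^0$, and its sectional curvature is at most
 $4$. Let $g$ be a metric with
 \[
  \|(\nabla^0)^k(g-g_0)\|\ \leq\ \varepsilon,\qquad k=0,\ldots,4.
 \]
 The difference of the two connections, the difference of the two curvature
 tensors, and their covariant derivatives are obtained from these tensors,
 $g^{-1}$ and the curvature of $g_0$ by composing multilinear maps.
 No trace is taken, so the bounds in operator norm do not involve the
 dimension. Thus $\|R^g-R^{g_0}\|$ and $\|\nabla^2R^g\|$ are
 $O(\varepsilon)$. We conclude that \textit{every metric within $C^4$
 distance $\varepsilon_0$ of a compact rank one symmetric space has almost
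 positive cross-curvature}.
\end{exmp}

\begin{exmp}[Ellipsoids]
 Let $M=\{x\in\mbR^{n+1}\mid\langle Ax,x\rangle=1\}$, where $A=\mathrm{Id}+E$
 is symmetric and $\|E\|\leq\varepsilon$. The second fundamental form is
 \[
  \mathrm{II}(a,b)\ =\
  \frac{\langle a,b\rangle+\langle Ea,b\rangle}{(1+\langle EAx,x\rangle)^{1/2}}.
 \]
 The tensors $\mathrm{II}-g$, $\nabla\mathrm{II}$ and $\nabla^2\mathrm{II}$
 have norm $O(\varepsilon)$, and the Gauss equation transfers these bounds to
 the curvature. So an ellipsoid of any dimension has almost positive
 cross-curvature if the ratio of its longest to its shortest axis is below
 an absolute constant greater than $1$.
\end{exmp}

\begin{exmp}[Large second derivative] \label{exmp:one-sided}
 Let $\zeta$ be the height function on the unit sphere $(S^2,g_0)$ and put
 $k_h=(\zeta^2+h^2)^{1/2}$ for $0<h\leq 1$. Since $k_h$ is even, there is a
 unique even solution $u_h$ of $-\Delta u_h-2u_h=k_h$. The functions $k_h$
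 are uniformly Lipschitz, so the $u_h$ are bounded in $C^2$ by the Schauder
 estimates. The metric $e^{2\varepsilon u_h}g_0$ has Gauss curvature
 \[
  K\ =\ e^{-2\varepsilon u_h}(1+2\varepsilon u_h+\varepsilon k_h).
 \]
 As $\Hess\,k_h\geq -g_0$, we have $K=1+O(\varepsilon)$ and
 $\Hess\,K\geq -O(\varepsilon)$, uniformly in $h$. Theorem~\ref{thm:main}
 therefore applies, although $\|\Hess\,K\|$ is of order $\varepsilon/h$ on the
 equator and tends to infinity as $h\to 0$.
\end{exmp}

\begin{exmp}[Products]
 The cross-curvature of a Riemannian product is the sum of those of the
 factors (\cite{kim2012}). Hence any product of the manifolds above, with
 arbitrary scaling of the factors, has non-negative cross-curvature and
 satisfies the MTW condition. The MTW condition on the factors alone would
 not give this.
\end{exmp}

\section{Proofs} \label{sec:proof}

\subsection{Proof of Lemma~\ref{lem:formula}}

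The boundary value problem for the Jacobi equation is non-degenerate on
$\NF(x)$, so $w_s$ is smooth in $s$. Its derivative in $s$ vanishes at $t=0$
and $t=1$. For every $z$ vanishing at both ends we have
$I_{v+s\eta}(w_s,z)=0$, and differentiation gives
\begin{align}
 \dot I(w,z)\ =\ -I(\dot w,z).
 \label{eqn:linearized}
\end{align}
By the same orthogonality, the first derivative of
$I_{v+s\eta}(w_s,w_s)$ is $(\partial_sI_{v+s\eta})(w_s,w_s)$. The second
derivative at $s=0$ is therefore
\[
 \ddot I(w,w)+2\dot I(w,\dot w)\ =\ \ddot I(w,w)-2I(\dot w,\dot w),
\]
which proves (\ref{eqn:formula}). The form $I$ is positive definite on maps
vanishing at both ends. So $I(\dot w,\dot w)\geq 0$, and (\ref{eqn:schwarz})
follows from (\ref{eqn:linearized}) and the Cauchy--Schwarz inequality.

\subsection{Proof of Theorem~\ref{thm:main}}

Assume condition $(\Lambda,\delta)$ with $0<\delta\leq 1$, and put
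$\sigma=\delta^{1/3}$. In this subsection $C$ denotes a positive constant
that depends only on $\Lambda$ and may change from line to line, and $O(r)$
denotes a quantity of norm at most $Cr$.

We use two elementary facts on an algebraic curvature tensor $T$.
By skew-symmetry,
\begin{align}
 |T(a,b,a',b')|\ \leq\ \|T\|\,|a\wedge b|\,|a'\wedge b'|.
 \label{eqn:wedge}
\end{align}
Also, if $Q(a,b)=T(a,b,a,b)$, the first Bianchi identity gives
\[
 6\,T(a,b,a',b')\ =\ \left.\partial_s\partial_t\right|_{s=t=0}
 \bigl\{Q(a+sa',b+tb')-Q(a+sb',b+ta')\bigr\}.
\]
Hence $\|T\|$ is at most an absolute constant times the supremum of $|Q|$
over orthonormal pairs. In particular, $\|R\|\leq C$.

\begin{lem}[First derivative of the curvature] \label{lem:first}
 We have $\|\nabla R\|\leq C\delta^{1/2}$. Consequently
 $\|R_v-R_0\|\leq C\delta^{1/2}|v|$ for all $v\in T_xM$.
\end{lem}

\begin{proof}
 Take a geodesic with unit initial velocity $u$ and parallel orthonormal
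 fields $a,b$ along it. The function $k(t)=R(a,b,a,b)$ satisfies
 $1\leq k\leq\Lambda$ and $k''\geq-\delta$ on $\mbR$. Thus
 $\Lambda\geq 1+k'(0)t-\delta t^2/2$ for all $t$. The choice
 $t=k'(0)/\delta$ gives $k'(0)^2\leq 2\delta\Lambda$. Since
 $k'(0)=(\nabla_uR)(a,b,a,b)$ and $\nabla_uR$ is an algebraic curvature
 tensor, the first bound follows. The second is obtained by integration along
 $\exp_x(tv)$.
\end{proof}

Next we differentiate $R_v$ in a direction that need not be radial.
Fix $x\in M$ and $v,\eta\in T_xM$ with $|\eta|=1$. Put $v_s=v+s\eta$, and
consider only $t\in[0,1]$ and those $s$ for which $|v_s|\leq 4$. Let
\[
 \gamma(s,t)=\exp_x(tv_s),\qquad P=P_{tv_s},\qquad T(s,t)=R_{tv_s}.
\]
Define a vector $j(s,t)\in T_xM$ and an endomorphism $B(s,t)$ of $T_xM$ by
\[
 \partial_s\gamma\ =\ Pj,\qquad D_s(Pa)\ =\ PBa\quad(a\in T_xM),
\]
where $D$ is the covariant derivative along $\gamma$. We have
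$\partial_t\gamma=Pv_s$ and $D_t(Pa)=0$. The identities
$D_t\partial_s\gamma=D_s\partial_t\gamma$ and
$D_tD_s-D_sD_t=R(\partial_t\gamma,\partial_s\gamma)$ then become Cartan's
equations
\begin{align}
 \partial_tj\ =\ \eta+Bv_s,\qquad \partial_tB\ =\ T(v_s,j),
 \label{eqn:cartan}
\end{align}
with $j=0$ and $B=0$ at $t=0$. Gronwall's inequality gives
$|j|+\|B\|\leq C$.

For an endomorphism $A$ and a $4$-tensor $U$, write
\[
 (A\cdot U)(a_1,\ldots,a_4)\ =\ \sum_{i=1}^4U(a_1,\ldots,Aa_i,\ldots,a_4),
\]
so that $\|A\cdot U\|\leq 4\|A\|\,\|U\|$. Put $N(a)=P^*(\nabla_{Pa}R)$. By
Lemma~\ref{lem:first}, $\|N(a)\|\leq C\delta^{1/2}|a|$. The Leibniz rule
gives
\begin{align}
 \partial_sT\ &=\ N(j)+B\cdot T,
 \label{eqn:T1}\\
 \partial_s^2T\ &=\ P^*(\nabla^2_{Pj,Pj}R)+N(\partial_sj+Bj)
 +B\cdot N(j)+(\partial_sB)\cdot T+B\cdot\partial_sT.
 \label{eqn:T2}
\end{align}
In particular $\|\partial_sT\|\leq C$. Differentiating (\ref{eqn:cartan}), we
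get
\begin{align}
 \begin{split}
 \partial_t\partial_sj\ &=\ B\eta+(\partial_sB)v_s,\\
 \partial_t\partial_sB\ &=\ (\partial_sT)(v_s,j)+T(\eta,j)+T(v_s,\partial_sj),
 \end{split}
 \label{eqn:cartan2}
\end{align}
again with zero initial values. Hence $|\partial_sj|+\|\partial_sB\|\leq C$.

The endomorphism $B$ is not small. The next lemma will show that its action
on the curvature tensor is.

\begin{lem}[Action of the curvature on itself] \label{lem:action}
 For all $a,b\in T_xM$,
 \[
  \|R_0(a,b)\cdot R_0\|\ \leq\ C\sigma|a|\,|b|.
 \]
\end{lem}

\begin{proof}
 We may assume $|a|=|b|=1$. Let $0<\rho\leq 1$, and apply the formulas above
 with $v=\rho a$, $\eta=b$ and $0\leq s\leq\rho$. Since $|v_s|\leq 2\rho$,
 the equations (\ref{eqn:cartan}) give $B=O(\rho)$ and $j=tb+O(\rho^2)$.
 By Lemma~\ref{lem:first}, $T=R_0+O(\delta^{1/2}\rho)$. Because
 $R_0(v_s,b)=\rho R_0(a,b)$, we obtain
 \[
  B(s,1)\ =\ \int_0^1T(v_s,j)\,dt
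  \ =\ \frac{\rho}{2}R_0(a,b)+O(\delta^{1/2}\rho^2+\rho^3).
 \]
 By (\ref{eqn:T1}),
 \[
  \partial_sT(s,1)\ =\ \frac{\rho}{2}R_0(a,b)\cdot R_0+O(\delta^{1/2}+\rho^3).
 \]
 The integral of the left-hand side over $0\leq s\leq\rho$ is
 $T(\rho,1)-T(0,1)=O(\delta^{1/2}\rho)$. Therefore
 $R_0(a,b)\cdot R_0=O(\delta^{1/2}\rho^{-1}+\rho^2)$. Take
 $\rho=\delta^{1/6}$.
\end{proof}

From now on $v\in\NF(x)$, so that $|v|<\pi$, and $|\eta|=1$. We write $T$,
$\dot T$ and $\ddot T$ for the values of $T$, $\partial_sT$ and
$\partial_s^2T$ at $s=0$. They are algebraic curvature tensors depending on
$t$.

\begin{lem}[Curvature in the radial frame] \label{lem:radial}
 For all $t\in[0,1]$ and $a,b\in T_xM$,
 \[
  \|\dot T\|\ \leq\ C\sigma,\qquad
  \ddot T(a,b,a,b)\ \geq\ -C\sigma|a\wedge b|^2.
 \]
\end{lem}

\begin{proof}
 By Lemma~\ref{lem:first}, $T(t)=R_0+O(\sigma)$ for every $t$. So
 Lemma~\ref{lem:action} implies
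 \begin{align}
  \|\{T(t')(a,b)\}\cdot T(t)\|\ \leq\ C\sigma|a|\,|b|
  \qquad\mbox{for all } t,t'\in[0,1].
  \label{eqn:action}
 \end{align}
 Since $B(t)=\int_0^tT(t')(v,j(t'))\,dt'$, this gives $B\cdot T=O(\sigma)$.
 Then $\dot T=O(\sigma)$ by (\ref{eqn:T1}).

 Now integrate the second equation of (\ref{eqn:cartan2}) from $0$ to $t$.
 Its first term is $O(\sigma)$ by what we have just proved, and
 (\ref{eqn:action}) applies to the other two. Hence
 $(\partial_sB)\cdot T=O(\sigma)$. Thus every term on the right-hand side of
 (\ref{eqn:T2}) except the first is $O(\sigma)$. The sum of these terms is the
 algebraic curvature tensor $\ddot T-P^*(\nabla^2_{Pj,Pj}R)$. By
 (\ref{eqn:condition}) and (\ref{eqn:wedge}),
 \[
  \ddot T(a,b,a,b)\ \geq\ -(\delta|j|^2+C\sigma)|a\wedge b|^2,
 \]
 and the lemma follows because $|j|\leq C$ and $\delta\leq\sigma$.
\end{proof}

We return to Lemma~\ref{lem:formula}, with $\xi\neq 0$. Let $\|\cdot\|_2$ be
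the $L^2$ norm on $[0,1]$, and put
\[
 X=\|w\wedge\eta\|_2,\qquad Y=\|w\wedge v\|_2,\qquad
 Z=I(\dot w,\dot w)^{1/2},\qquad m=|w'(1)|.
\]
The definition of the index form gives
\begin{align}
 -\dot I(w,z)\ &=\ \int_0^1\bigl\{T(w,\eta,z,v)+T(w,v,z,\eta)
 +\dot T(w,v,z,v)\bigr\}\,dt,
 \label{eqn:I1}\\
 -\ddot I(w,w)\ &=\ \int_0^1\bigl\{2T(w,\eta,w,\eta)+4\dot T(w,v,w,\eta)
 +\ddot T(w,v,w,v)\bigr\}\,dt.
 \label{eqn:I2}
\end{align}
The sectional curvature is at least $1$. So (\ref{eqn:formula}),
(\ref{eqn:wedge}), (\ref{eqn:I2}) and Lemma~\ref{lem:radial} yield
\begin{align}
 \cS_x(v)(\xi,\eta)\ \geq\ 2X^2+2Z^2-C\sigma(X^2+Y^2).
 \label{eqn:with-error}
\end{align}
It remains to absorb $Y$. This cannot be done with $X$ alone, since $w$ may
be nearly parallel to $\eta$. In that case we use $Z$.

\begin{lem}[Absorption of the error] \label{lem:absorption}
 If $\sigma$ is smaller than a constant depending only on $\Lambda$, then
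 \[
  Y+|v\wedge\eta|\,m\ \leq\ C(X+Z).
 \]
\end{lem}

\begin{proof}
 The Jacobi equation gives $|w''|\leq C|w|$, and $w(1)=0$. Hence, by
 Gronwall's inequality,
 \begin{align}
  |w|+|w'|+|w''|\ \leq\ Cm\qquad\mbox{on } [0,1].
  \label{eqn:upper}
 \end{align}
 In particular $m>0$ and $X\leq Cm$. By Taylor's formula,
 $|w(t)|\geq m(1-t)/2$ on an interval $[1-1/C,1]$. Putting $\chi(t)=t(1-t)$,
 we obtain
 \begin{align}
  m^2\ \leq\ C\int_0^1\chi|w|^2\,dt.
  \label{eqn:lower}
 \end{align}

 Write $w=\lambda\eta+w_\perp$ with $w_\perp\perp\eta$, so that
 $\|w_\perp\|_2=X$. Write also $v=\alpha\eta+pe$, where $e$ is a unit vector
 orthogonal to $\eta$ and $p=|v\wedge\eta|<\pi$. Then
 $w\wedge v=\lambda p\,\eta\wedge e+w_\perp\wedge v$, and (\ref{eqn:upper})
 gives
 \begin{align}
  Y\ \leq\ Cpm+\pi X.
  \label{eqn:Y}
 \end{align}

 We test (\ref{eqn:schwarz}) with $z=\chi\lambda e$. This map vanishes at both
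 ends, and $|z|+|z'|\leq Cm$. As the curvature is non-negative,
 $I(z,z)\leq\|z'\|_2^2\leq Cm^2$. Hence $|\dot I(w,z)|\leq CmZ$. On the other
 hand,
 \begin{align*}
  T(w,\eta,z,v)\ &=\ T(w_\perp,\eta,z,v),\\
  T(w,v,z,\eta)\ &=\ T(w_\perp,v,z,\eta)-p\chi\lambda^2\,T(\eta,e,\eta,e).
 \end{align*}
 Substituting in (\ref{eqn:I1}) and using $T(\eta,e,\eta,e)\geq 1$, we find
 \begin{align*}
  p\int_0^1\chi\lambda^2\,dt
  \ &\leq\ \dot I(w,z)
  +\int_0^1\bigl\{T(w_\perp,\eta,z,v)+T(w_\perp,v,z,\eta)\bigr\}\,dt\\
  &\qquad+\int_0^1\dot T(w,v,z,v)\,dt\\
  \ &\leq\ Cm(Z+X+\sigma Y).
 \end{align*}
 Moreover, $p\int_0^1\chi|w_\perp|^2\,dt\leq\pi X^2\leq CmX$. Add these two
 bounds, apply (\ref{eqn:lower}), and divide by $m$. The result is
 \[
  pm\ \leq\ C(X+Z+\sigma Y).
 \]
 Together with (\ref{eqn:Y}), this gives $Y+pm\leq C(X+Z)+C\sigma Y$.
 The last term is absorbed as soon as $C\sigma\leq 1/2$.
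\end{proof}

We can now finish the proof of Theorem~\ref{thm:main}. Choose
$\delta=\delta(\Lambda)$ so small that Lemma~\ref{lem:absorption} applies and,
by that lemma, the error in (\ref{eqn:with-error}) is at most $X^2+Z^2$. Then
\begin{align}
 \cS_x(v)(\xi,\eta)\ \geq\ X^2+Z^2.
 \label{eqn:positive}
\end{align}
We bound the three terms in the theorem by $X+Z$. Since
$|\xi|=|w(0)|\leq Cm$, Lemma~\ref{lem:absorption} gives
\[
 |v\wedge\eta|\,|\xi|\ \leq\ C(X+Z).
\]
By the Jacobi equation and (\ref{eqn:wedge}),
$|w_\perp''|\leq|w''|\leq C|w\wedge v|$. With $\beta(t)=t(1-t)^2$,
integration by parts gives
$w_\perp(0)=\int_0^1(\beta w_\perp''-\beta''w_\perp)\,dt$. Hence
\[
 |\xi\wedge\eta|\ =\ |w_\perp(0)|\ \leq\ C(X+Y)\ \leq\ C(X+Z).
\]
Finally, $\xi=\lambda(0)\eta+w_\perp(0)$ implies
$|v\wedge\xi|\leq|v\wedge\eta|\,|\xi|+\pi|\xi\wedge\eta|\leq C(X+Z)$.
These three bounds and (\ref{eqn:positive}) prove the theorem for $|\eta|=1$
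and $\xi\neq 0$. The general case follows by homogeneity.

\begin{rem} \label{rem:necessary}
 The same formulas show that a lower bound on $\nabla^2R$ is needed.
 On any manifold, take $\eta=\xi$ and let $v\to 0$, now with error terms
 depending on the manifold. Then $w=(1-t)\xi+O(|v|^2)$ and
 $\ddot T=t^2\nabla^2_{\xi,\xi}R+O(|v|)$. By (\ref{eqn:linearized}) and
 (\ref{eqn:I1}), $-\dot w''=(1-t)R(\xi,v)\xi+O(|v|^2)$. So
 (\ref{eqn:formula}) and (\ref{eqn:I2}) give
 \[
  \cS_x(v)(\xi,\xi)\ =\ \frac{1}{30}(\nabla^2_{\xi,\xi}R)(\xi,v,\xi,v)
  +\frac{2}{45}|R(\xi,v)\xi|^2+O(|v|^3).
 \]
 Thus the cross-curvature takes negative values if $\nabla^2R$ is
 sufficiently negative on such vectors, however well the sectional curvature
 is pinched. Expansions of this kind were studied by \cite{FRV2010} and
 \cite{lee2010}.
 \qed
\end{rem}

\subsection{Proof of Theorem~\ref{thm:global}}

For $v\in\NF(x)$, put $\Phi(v)=\max_{|\xi|=1}\{-H_x(v)(\xi,\xi)\}$. This
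function is continuous. By Theorem~\ref{thm:main}, it is convex on every
segment contained in $\NF(x)$.

\begin{lem} \label{lem:blow-up}
 If $v_k\in\NF(x)$ and $v_k\to v\notin\NF(x)$, then $\Phi(v_k)\to\infty$.
\end{lem}

\begin{proof}
 On maps vanishing at both ends, $I_v$ is a limit of positive forms and is
 therefore non-negative. Hence there is no conjugate point for $t<1$, and
 $t=1$ is conjugate. Let $z$ be a Jacobi field with $z(0)=z(1)=0$ and
 $|z'(0)|=1$. Put $\xi=z'(0)$ and $w=(1-t)\xi$. Integration by parts gives
 $I_v(z,z)=0$ and $I_v(w,z)=-1$. By (\ref{eqn:minimum}), for every $r>0$,
 \[
  \limsup_{k\to\infty}H_x(v_k)(\xi,\xi)
  \ \leq\ I_v(w+rz,w+rz)\ =\ I_v(w,w)-2r.
 \]
 Let $r\to\infty$.
\end{proof}

To prove (i), take $v_0,v_1\in\NF(x)$ and consider the set of $r\in[0,1]$ for
which the segment $[rv_0,rv_1]$ lies in $\NF(x)$. This set contains $0$ and
is open in $[0,1]$. On each such segment, $\Phi$ is bounded by its maximum on
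the compact set $[0,v_0]\cup[0,v_1]\subset\NF(x)$. By
Lemma~\ref{lem:blow-up}, the set is also closed. So it contains $1$.

The proof of (ii) adapts the argument of \cite{kim2012} for the sliding
mountain. We work on the nonfocal domain, as in \cite{FR2009}, and treat cut
points by the barrier method of \cite{calabi1958}.

Fix $v\in\NF(x)$ and $\eta\in T_xM$. Put $y_s=\exp_x(v+s\eta)$ and $y=y_0$,
and let $\dot y$ and $\ddot y$ be the velocity and covariant acceleration of
this curve at $s=0$. Define
\[
 G(q)\ =\ H_y(q)(\dot y,\dot y)-\langle q,\ddot y\rangle,\qquad q\in\NF(y).
\]

\begin{lem} \label{lem:G}
 We have $G\leq|\eta|^2$ on $\NF(y)$.
\end{lem}

\begin{proof}
 By Theorem~\ref{thm:main} and (i), $G$ is a concave function on a convex
 open set. Let $q_0=-P_vv$ be the initial velocity of the reversed geodesic
 from $y$ to $x$. Positivity of the index form is invariant under reversal, so
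 $q_0\in\NF(y)$. Let $\hat c$ be the function (\ref{eqn:branch}) near
 $(x,y)$. For $q$ near $q_0$, the function $\hat c(\exp_yq,\cdot)$ has
 gradient $-q$ and Hessian $H_y(q)$ at $y$. Therefore
 \[
  G(q)\ =\ \left.\frac{d^2}{ds^2}\right|_{s=0}\hat c(\exp_yq,y_s).
 \]
 Since $\hat c(x,y_s)=|v+s\eta|^2/2$, we get $G(q_0)=|\eta|^2$. The gradient
 of $\hat c(\cdot,y_s)$ at $x$ is $-(v+s\eta)$, which is affine in $s$. So
 $q_0$ is a critical point of $G$, and hence a global maximum.
\end{proof}

Let $z\in M$, and choose $q\in\cI(y)$ with $\exp_yq=z$. For $0<r<1$, the
vector $rq$ lies in the injectivity domain of $y$. Put $z_r=\exp_y(rq)$.
The triangle inequality and convexity of the square give
\[
 c(z,y')\ \leq\ \frac{1}{2}\bigl\{(1-r)|q|+d(z_r,y')\bigr\}^2
 \ \leq\ \frac{1-r}{2}|q|^2+\frac{1}{r}c(z_r,y')
\]
for all $y'$, with equality at $y'=y$. The function $c(z_r,\cdot)$ is smooth
near $y$, with gradient $-rq$ and Hessian $H_y(rq)$ at $y$. Thus
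$s\mapsto f_z(v+s\eta)$ is touched from above at $s=0$ by a smooth function
whose second derivative there is
\[
 \frac{1}{r}G(rq)-|\eta|^2\ \leq\ \Bigl(\frac{1}{r}-1\Bigr)|\eta|^2,
\]
by Lemma~\ref{lem:G}. The right-hand side tends to $0$ as $r\to 1$.

A continuous function $f$ on an interval with this property at every point is
concave. Indeed, for any $\varepsilon>0$ and any affine function $\ell$, the
function $f(s)-\varepsilon s^2-\ell(s)$ has no interior local minimum. Hence
$f_z$ is concave on $\NF(x)$, and by continuity on its closure. This proves
(ii).

For (iii), take $z=x$. We have $f_x\leq 0$, with equality exactly on
$\cI(x)$. So $\cI(x)$ is the superlevel set $\{f_x\geq 0\}$ of a concave
function on the closure of $\NF(x)$, and it is convex.

\subsection{Proof of Corollary~\ref{cor:convex}}

As in \cite{sei2009} and \cite{FKM2011}, the corollary follows from the
concavity in (ii). Let $\phi_0$ and $\phi_1$ be $c$-convex, and fix $x\in M$.
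For $i=0,1$, choose $y_i$ such that $x$ minimizes $\phi_i+c(\cdot,y_i)$, and
choose $v_i\in\cI(x)$ with $\exp_xv_i=y_i$. Then
$\phi_i(z)-\phi_i(x)\geq-f_z(v_i)$ for all $z\in M$.
For $t\in[0,1]$, put $\phi_t=(1-t)\phi_0+t\phi_1$, $v_t=(1-t)v_0+tv_1$ and
$y_t=\exp_xv_t$. By (iii), $c(x,y_t)=|v_t|^2/2$. By (ii),
\begin{align*}
 \phi_t(z)-\phi_t(x)
 \ &\geq\ -(1-t)f_z(v_0)-tf_z(v_1)\\
 \ &\geq\ -f_z(v_t)\ =\ c(x,y_t)-c(z,y_t).
\end{align*}
So $x$ minimizes $\phi_t+c(\cdot,y_t)$. As $x$ was arbitrary, $\phi_t$ is
$c$-convex.

\section{Discussion} \label{sec:discussion}

The proof of Theorem~\ref{thm:main} has three ingredients: the formula for the
second derivative of a minimum (Lemma~\ref{lem:formula}), the slow variation
of the curvature in the radial frame (Lemma~\ref{lem:radial}), and the choice
of a test field (Lemma~\ref{lem:absorption}). The index form enters
(\ref{eqn:schwarz}) only through an upper bound on $I(z,z)$, which is why its
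degeneration at conjugate points does no harm. All estimates are in operator
norm and no compactness argument is used, which is why the dimension does not
appear.

The constant $\delta(\Lambda)$ can be computed from the proof, but it is small
and we have not tried to optimize it. By Lemma~\ref{lem:first}, the criterion
applies only to manifolds whose curvature tensor is almost parallel. It is not
a characterization of non-negative cross-curvature. We do not know whether
$\delta$ can be chosen independently of $\Lambda$.

Strict positivity of the sectional curvature is used in
(\ref{eqn:with-error}) and in Lemma~\ref{lem:absorption}. Symmetric spaces of
compact type and higher rank have non-negative cross-curvature by
Remark~\ref{rem:symmetric}. However, they contain flat planes, so arbitrarily
small perturbations create negative sectional curvature and destroy the MTW
condition. Among compact symmetric spaces of dimension at least two,
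non-negative cross-curvature is therefore stable exactly for those listed in
Example~\ref{exmp:projective}.

\begin{thebibliography}{99}

\bibitem[Calabi(1958)]{calabi1958}
Calabi, E. (1958). An extension of E.~Hopf's maximum principle with an
application to Riemannian geometry. \textit{Duke Math. J.} 25, 45--56.

\bibitem[Cheeger and Ebin(1975)]{CE1975}
Cheeger, J. and Ebin, D.~G. (1975). \textit{Comparison Theorems in Riemannian
Geometry}. North-Holland, Amsterdam.

\bibitem[Delano\"e and Ge(2011)]{DG2011}
Delano\"e, Ph. and Ge, Y. (2011). Locally nearly spherical surfaces are
almost-positively $c$-curved. \textit{Methods Appl. Anal.} 18.
arXiv:1009.3586.

\bibitem[Delano\"e and Rouvi\`ere(2013)]{DR2013}
Delano\"e, Ph. and Rouvi\`ere, F. (2013). Positively curved Riemannian locally
symmetric spaces are positively squared distance curved.
\textit{Canad. J. Math.} 65, 757--767.

\bibitem[Figalli, Kim and McCann(2011)]{FKM2011}
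Figalli, A., Kim, Y.-H. and McCann, R.~J. (2011). When is multidimensional
screening a convex program? \textit{J. Econom. Theory} 146, 454--478.

\bibitem[Figalli and Rifford(2009)]{FR2009}
Figalli, A. and Rifford, L. (2009). Continuity of optimal transport maps and
convexity of injectivity domains on small deformations of $S^2$.
\textit{Comm. Pure Appl. Math.} 62, 1670--1706.

\bibitem[Figalli, Rifford and Villani(2010)]{FRV2010}
Figalli, A., Rifford, L. and Villani, C. (2010). On the Ma--Trudinger--Wang
curvature on surfaces. \textit{Calc. Var. Partial Differential Equations} 39,
307--332.

\bibitem[Figalli, Rifford and Villani(2012)]{FRV2012}
Figalli, A., Rifford, L. and Villani, C. (2012). Nearly round spheres look
convex. \textit{Amer. J. Math.} 134, 109--139.

\bibitem[Ge and Ye(2021)]{GY2021}
Ge, Y. and Ye, J. (2021). Regularity of optimal transport maps on locally
nearly spherical manifolds. \textit{Ann. Fac. Sci. Toulouse Math.} (6) 30,
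353--409.

\bibitem[Kim(2008)]{kim2008}
Kim, Y.-H. (2008). Counterexamples to continuity of optimal transport maps on
positively curved Riemannian manifolds. \textit{Int. Math. Res. Not.} 2008.

\bibitem[Kim and McCann(2010)]{kim2010}
Kim, Y.-H. and McCann, R.~J. (2010). Continuity, curvature, and the general
covariance of optimal transportation. \textit{J. Eur. Math. Soc.} 12,
1009--1040.

\bibitem[Kim and McCann(2012)]{kim2012}
Kim, Y.-H. and McCann, R.~J. (2012). Towards the smoothness of optimal maps on
Riemannian submersions and Riemannian products (of round spheres in
particular). \textit{J. Reine Angew. Math.} 664, 1--27.

\bibitem[Lebedeva, Petrunin and Zolotov(2019)]{LPZ2019}
Lebedeva, N., Petrunin, A. and Zolotov, V. (2019). Bipolar comparison.
\textit{Geom. Funct. Anal.} 29, 258--282.

\bibitem[Lee(2010)]{lee2010}
Lee, P.~W.~Y. (2010). New computable necessary conditions for the regularity
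theory of optimal transportation. \textit{SIAM J. Math. Anal.} 42.
arXiv:0912.4795.

\bibitem[Loeper(2009)]{loeper2009}
Loeper, G. (2009). On the regularity of solutions of optimal transportation
problems. \textit{Acta Math.} 202, 241--283.

\bibitem[Ma, Trudinger and Wang(2005)]{ma2005}
Ma, X.-N., Trudinger, N.~S. and Wang, X.-J. (2005). Regularity of potential
functions of the optimal transportation problem.
\textit{Arch. Ration. Mech. Anal.} 177, 151--183.

\bibitem[McCann(2001)]{mccann2001}
McCann, R.~J. (2001). Polar factorization of maps on Riemannian manifolds.
\textit{Geom. Funct. Anal.} 11, 589--608.

\bibitem[OpenAI(2026a)]{openai2026a}
OpenAI (2026a). Global support and convex injectivity domains under weak MTW.
Preprint, github.com/openai/math.

\bibitem[OpenAI(2026b)]{openai2026b}
OpenAI (2026b). Uniform bi-H\"older transport from weak MTW.
Preprint, github.com/openai/math.

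\bibitem[Sei(2009)]{sei2009}
Sei, T. (2009). A Jacobian inequality for gradient maps on the sphere and its
application to directional statistics. arXiv:0906.0874.

\end{thebibliography}

\end{document}
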